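\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\setlist{itemsep=1pt,topsep=3pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ED}{\mathsf{ED}}
\newcommand{\GED}{\textsc{Gap Edit Distance}}
\newcommand{\Search}{\textsc{Search}}
\newcommand{\Test}{\textsc{Test}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\Ohat}{\hat{\mathcal{O}}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\spn}{span}

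\title{Gap Edit Distance with Gap $1+\eps$:\\ Sublinear Time and Almost-Optimal Non-Adaptive Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the task of deciding, in sublinear time, whether two strings of length at most $n$ have edit distance at most $k$ or more than $(1+\eps)k$.

For all constants $\eps,\delta>0$, we give a randomized algorithm with running time $\Oh(n^{\delta}(n/k+k))$. This is truly sublinear whenever $n^{\Omega(1)}\le k\le n^{1-\Omega(1)}$. For $k\le\sqrt n$, it matches the cost of estimating Hamming distance up to the factor $n^\delta$. The best published bound for any subpolynomial gap is $\Oh(n/k+k^{2+o(1)})$, due to Bringmann, Cassis, Fischer, and Kociumaka [SODA 2024], who asked whether a constant gap is possible in time $n^{o(1)}(n/k+\mathrm{poly}(k))$.

We also solve the problem for every $k$ with $\Oh(n^{1+\delta}/\sqrt k)$ non-adaptive queries. Up to the factor $n^\delta$, this meets the lower bound of Goldenberg, Kociumaka, Krauthgamer, and Saha [FOCS 2022], whose algorithm needs a superpolylogarithmic gap.
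\end{abstract}

\section{Introduction}

The \emph{edit distance} $\ED(X,Y)$ is the least number of insertions, deletions, and substitutions that turn a string $X$ into a string $Y$. For algorithms that read their whole input, its approximability is now well understood. Running time close to linear was achieved first with a subpolynomial factor~\cite{AO12}, then with a polylogarithmic factor~\cite{AKO10}, and, following~\cite{CDGKS18}, with a constant factor~\cite{AN20}. Mao and Rubinstein~\cite{MR26} obtained factor $1+\eps$ in slightly subquadratic time, and a recent preprint by OpenAI~\cite{OAI26} obtains it in time $n^{1+o(1)}$.

Much less accuracy is available in sublinear time. Here the standard formulation is $(k,K)$-\GED: given random access to the strings, answer YES if $\ED(X,Y)\le k$ and NO if $\ED(X,Y)>K$. The first algorithms needed a polynomial \emph{gap} $K/k$~\cite{BEK03,AO12,GKS19,KS20,BCR20}. Goldenberg, Kociumaka, Krauthgamer, and Saha~\cite{GKKS22} showed that the non-adaptive query complexity for such gaps is $\tilde\Theta(n\sqrt k/K)$. They also obtained $\Ohat(n/\sqrt k)$ queries for a subpolynomial gap.\footnote{We write $\Ot(\cdot)$ to suppress factors $\log^{\Oh(1)}n$ and $\Ohat(\cdot)$ to suppress factors $n^{o(1)}$.} With adaptive queries, Bringmann, Cassis, Fischer, and Nakos~\cite{BCFN22} reached gap $k^{o(1)}$ in time $\Ohat(n/k+k^4)$. Bringmann, Cassis, Fischer, and Kociumaka~\cite{BCFK24} improved the time to $\Ohat(n/k+k^2)$. Both algorithms estimate the tree distance of~\cite{AKO10}, so their gap is at least polylogarithmic.

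\paragraph*{Technical Contributions}
These results leave three basic questions. The first two are raised in~\cite{BCFK24}.
\begin{itemize}
\item Can a constant gap be handled in time $\Ohat(n/k+\mathrm{poly}(k))$?
\item Can a small gap be handled in truly sublinear time when $k\ge\sqrt n$?
\item Does the non-adaptive lower bound of~\cite{GKKS22} remain tight as the gap approaches $1$?
\end{itemize}
Up to a factor $n^\delta$ for arbitrarily small $\delta$, we answer them positively with gap $1+\eps$ (the second one for $k\le n^{1-\Omega(1)}$). In all statements, $|X|,|Y|\le n$ and $1\le k\le n$.

\begin{theorem}\label{thm:main}
For all constants $\eps,\delta>0$, there is a randomized algorithm that solves $(k,(1+\eps)k)$-\GED{} with high probability in time $\Oh(n^{\delta}(n/k+k))$.
\end{theorem}

Telling $0^n$ from a string with $2k+1$ randomly placed ones takes $\Omega(n/k)$ queries. Hence Theorem~\ref{thm:main} is optimal up to the factor $n^\delta$ for all $k\le\sqrt n$. The corresponding range in~\cite{BCFK24} is $k\le n^{1/3}$, with gap $k^{o(1)}$. The distance need not be known in advance: start at threshold $\sqrt n$ and move up or down geometrically until the answer changes. This gives a $(1+\eps)$-approximation of $k=\ED(X,Y)$ in time $\Oh(n^\delta(\frac{n}{k+1}+k))$.

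\begin{theorem}\label{thm:na}
For all constants $\eps,\delta>0$, the $(k,(1+\eps)k)$-\GED{} problem can be solved with high probability using $\Oh(n^{1+\delta}/\sqrt k)$ non-adaptive queries. If $Y$ is known, then $\Oh(n^{1+\delta}/k)$ non-adaptive queries to $X$ suffice.
\end{theorem}

The lower bound of~\cite{GKKS22} is $\Omega(n/\sqrt k)$ when $(1+\eps)k\le n/6$, so the first bound is tight up to $n^\delta$. The second bound is tight in the same sense. It reduces the gap in the asymmetric query model of~\cite{AKO10} from polylogarithmic to $1+\eps$.

\begin{table}[t]
\centering\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|}
\hline
Gap & Complexity & Non-Adaptive & Reference\\ \hline\hline
$k^{c-1}$ for $c>1$ & $\Ot(n/k^{\min(c-0.5,\,2c-2)})$ time & Yes & \cite{GKKS22}\\
$n^{o(1)}$ & $\Ohat(n/\sqrt k)$ queries & Yes & \cite{GKKS22}\\
$k^{o(1)}$ & $\Ohat(n/k+k^4)$ time & No & \cite{BCFN22}\\
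$k^{o(1)}$ & $\Ohat(n/k+k^2)$ time & No & \cite{BCFK24}\\ \hline
$\Oh_\delta(1)$ & $\Oh(n^{1+\delta})$ time & reads everything & \cite{AN20}\\
$1+\eps$ & $\Ohat(n)$ time & reads everything & \cite{OAI26}\\ \hline
$1+\eps$ & $\Oh(n^\delta(n/k+k))$ time & No & Theorem~\ref{thm:main}\\
$1+\eps$ & $\Oh(n^{1+\delta}/\sqrt k)$ queries & Yes & Theorem~\ref{thm:na}\\ \hline
\end{tabular}
\caption{Algorithms for \GED{} with lower threshold $k$.}
\end{table}

We shrink the gap in a constant number of rounds. Section~\ref{sec:weak} achieves gap $n^\delta$ within the desired time. Section~\ref{sec:wrap} reduces each later round to a \emph{combiner}. This is a procedure that assembles the distance of an interval from a few queries about its parts, guided by the estimates of the previous round. Both sections rest on one observation: by the triangle inequality, the shifts at which two strings nearly match are generated by $\Oh(\log n)$ of them. It replaces the case analysis of periodicity in~\cite{GKS19,KS20,BCFN22,BCFK24}, and it tolerates edits. Sections~\ref{sec:polylog} and~\ref{sec:fine} give combiners for a polylogarithmic gap and for gap $1+\eps$. Sections~\ref{sec:assembly} and~\ref{sec:na} derive the two theorems.

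\paragraph*{Open Questions}
For $k>\sqrt n$, our query bounds do not meet the adaptive lower bound of about $\sqrt n$~\cite{BEK03,AN10}. For the algorithm of Theorem~\ref{thm:na}, we claim only polynomial running time. Our bounds are asymptotic for fixed $\eps$ and $\delta$, and the hidden constants are very large.

\paragraph*{Related Work}
Section~\ref{sec:fine} owes its plan to~\cite{OAI26}, which builds on the multiscale deviation argument of~\cite{MR26}. From~\cite{OAI26} we take three ideas: predicting an alignment from coarse costs, bounding the failures of the prediction by a telescoping variance, and running an optimistic learner~\cite{RS13} in the predicted band over several passes. That algorithm evaluates all children of a node and takes more than linear time. We add a way to sample the children and a bound on the set of relevant states. No theorem of~\cite{OAI26} is assumed.

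Our random thresholds are a form of precision sampling~\cite{AKO10}. The update rule of our learner follows~\cite{CMS07,SL14}. Our estimator is a nested multilevel Monte Carlo scheme in the spirit of~\cite{Gil08,EHJK19}. Lemma~\ref{lem:span}(a) is the usual counting bound for dissociated sets~\cite{TV06}, and the loop in Section~\ref{sec:weak} resembles Clarkson's constraint generation~\cite{Cla95}.

\section{Preliminaries}

Throughout, $\eps\le\frac1{10}$, $\delta$, and $D$ are positive constants, and $n$ is sufficiently large. Hidden constants may depend on them, except in exponents of the form $B^{\Oh(1)}$ and $(\cdot)^{\Oh(D)}$, where they are absolute. All positions, shifts, and thresholds have magnitude $n^{\Oh(1)}$. \emph{With high probability} (w.h.p.) means with probability $1-n^{-C}$ for a constant $C$ of our choice. A bound on the expected cost becomes a worst-case bound, at the price of a factor $\Oh(\log n)$, by restarting long runs.

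We extend $X$ and $Y$ to all of $\Z$ with a padding symbol and write $X_I$ for the substring on an interval $I$. The \emph{alignment graph} has vertices $(i,s)\in\Z^2$, where $s$ is called the \emph{shift}. The edge $(i,s)\to(i+1,s)$ costs $0$ if $X[i]=Y[i+s]$ and $1$ otherwise. The edges $(i,s)\to(i+1,s-1)$ and $(i,s)\to(i,s\pm1)$ cost $1$. For $I=[i\dd i')$ and a \emph{state} $\sigma=(p,q)$, let $c_I(\sigma)$ be the distance from $(i,p)$ to $(i',q)$. We abbreviate $c_I(s):=c_I(s,s)$.

\begin{fact}\label{fct:basic}
The following hold for $I=[i\dd i')$.
\begin{enumerate}[label=(\alph*)]
\item $c_I(p,q)=\ED(X_I,Y[i+p\dd i'+q))$ if $i+p\le i'+q$, and $c_I(p,q)=p-q$ otherwise.
\item $|p-q|\le c_I(p,q)\le|p-q|+|I|$, and $c_I$ is $1$-Lipschitz in each coordinate. If $I'$ directly follows $I$, then $c_{I\cup I'}(p,q)=\min_s (c_I(p,s)+c_{I'}(s,q))$.
\item $c_W(s)\le c_I(s)$ for every interval $W\subseteq I$.
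\item For every $p$, there is a measure $\mu$ on $I$ of total mass $c_I(p)$ such that every interval $W\subseteq I$ has a shift $s$ with $|s-p|\le c_I(p)$ and $c_W(s)\le2\mu(W)$.
\end{enumerate}
\end{fact}
\begin{proof}
In (a), the stated value is attained by a path, and it grows along each edge by at most the cost of that edge. Part (b) is immediate. For (c), removing the first or the last character from both strings cannot increase their distance. For (d), charge the edges of an optimal path to the positions where they occur, and let $s$ be the shift at which the path enters $W$.
\end{proof}

For a set $\G$ of integers, $\spn(\G)$ consists of all numbers $g_0+\sum_{i=1}^t(g_i-g_i')$, where $t\ge0$ and $g_0,g_1,g_1',\dots,g_t,g'_t$ are distinct elements of $\G$.

\begin{lemma}\label{lem:span}
There is $\lambda=\Oh(\log n)$ such that the following hold.
\begin{enumerate}[label=(\alph*)]
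\item Every sequence of $\lambda$ shifts has an element in the span of its predecessors.
\item Let $g_0,g_1,g_1',\dots,g_t,g_t'$ be shifts with pairwise differences at most $r$, and let $\Delta=\sum_{i=1}^t(g_i-g_i')$. If $W'$ extends the interval $W$ by at least $tr$ on both sides, then
\[\ED(Y_{W+g_0},Y_{W+g_0+\Delta})\le\sum_{i=1}^t\big(c_{W'}(g_i)+c_{W'}(g_i')\big).\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) There are $2^\lambda$ sets of indices and only $\lambda^2n^{\Oh(1)}$ pairs (size, sum). So two different sets have equal sizes and equal sums. Remove their intersection and solve for the last remaining element.

(b) Let $\Delta_i$ be the $i$th partial sum and $W_i=W+g_0+\Delta_{i-1}-g_i'\subseteq W'$. Then $Y_{W+g_0+\Delta_{i-1}}=Y_{W_i+g_i'}$ and $Y_{W+g_0+\Delta_i}=Y_{W_i+g_i}$. Apply the triangle inequality through $X_{W_i}$, and then Fact~\ref{fct:basic}(c).
\end{proof}

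If $\G$ lies in an interval $J$ and $|\G|\le\lambda$, then dynamic programming computes $\spn(\G)$, with a representation of each element, in time $\Ot(|J|)$.

We use two known algorithms. The second is obtained by sliding a window with the dynamic algorithm of~\cite{KMS23}, whose approximation factor and amortized update time are $n^{o(1)}$. The same use appears in~\cite{BCFK24}.

\begin{theorem}[\cite{LV88}]\label{thm:lv}
After near-linear-time preprocessing of two strings, one can decide in time $\Oh(m^2)$ whether two given substrings are at distance at most $m$, for any $m\ge1$.
\end{theorem}

\begin{theorem}[\cite{KMS23}]\label{thm:kms}
There is $\alpha=n^{o(1)}$ such that, given intervals $I$ and $J$, one can compute w.h.p.\ a number in $[c_I(s),\alpha c_I(s)]$ for every $s\in J$ in total time $\Ohat(|I|+|J|)$.
\end{theorem}

The object passed from one round to the next is the following.

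\begin{definition}
An \emph{$(A,\Theta)$-scanner} receives intervals $I,J$ with $|I|\le n$ and an integer $m\ge1$. In time $\Oh(\Theta\cdot(|I|/m+|J|+m))$, it outputs a set $S$ such that, w.h.p.,
\[\{s\in J:c_I(s)\le m\}\subseteq S\subseteq\{s\in J:c_I(s)\le Am\}.\]
\end{definition}

\section{A Small Polynomial Gap}\label{sec:weak}

\begin{theorem}\label{thm:weak}
For every constant $\delta>0$, there is an $(n^\delta,n^\delta)$-scanner.
\end{theorem}

\subsection{Overview}
To verify a candidate shift, we split the interval into $b$ parts and search each part near the candidate. We cannot afford to verify every candidate. Therefore, a failed verification leaves a small certificate, called a \emph{probe}, that can be evaluated quickly on all shifts. A probe is small on good shifts and large on the refuted candidate, and it obeys the triangle inequality. By Lemma~\ref{lem:span}, only $\Oh(\log n)$ candidates are then ever tried.

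\subsection{Probes}
Let $b\in[n^{1/D},2n^{1/D})$ be a power of two. A \emph{block} of height $h\le D$ is an interval $u$ of length $b^h$. It splits into \emph{children} $u_1,\dots,u_b$ of height $h-1$. Let $u^{[t]}$ be $u$ extended by $t|u|$ on both sides. Set
\[\theta_h=(8\lambda^2\alpha)^{-h},\qquad \nu=\theta_D/D,\qquad N=\lceil\log^2n/\theta_D\rceil=n^{o(1)}.\]

A \emph{probe} $\tau$ has a root label $(u,m)$, where $u$ is a block and $m>0$. It has at most $\lambda N$ \emph{subprobes}, each labeled with a child of $u$. For a \emph{cut height} $e$ and a \emph{margin} $t$, its value at a shift $s$ is
\[
\tau^{e,t}(s)=\begin{cases}
\min\big(1,\;c_{u^{[t]}}(s)/m\big)&\text{if $u$ has height at most $e$,}\\[2pt]
\frac1{\lambda N}\sum_{\text{subprobes }\phi}\ \min_{s'}\big(\phi^{e,t}(s')+\frac{|s-s'|}{Nm}\big)&\text{otherwise.}
\end{cases}
\]
Values lie in $[0,1]$ and are nondecreasing in $t$. Each minimum is attained with $|s-s'|\le Nm$.

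\subsection{The Algorithm}
The procedure $\Search(u,J,m,\beta)$ receives a block $u$ of height $h$, an interval $J$ of shifts, a real \emph{budget} $m>0$, and a \emph{tolerance} $\beta\ge b(16N)^hm$. It outputs a set $S\subseteq J$ and a set $\G\subseteq J$ of \emph{verified} shifts. If $\G=\emptyset$, the call \emph{fails} and also outputs a probe $\tau$.

Let $x=Nm$ and $r=|J|+(4N)^hm$. Let $e_0$ be the least integer with $b^{e_0}\ge3\lambda r$. Initially, $\tau$ has label $(u,m)$ and no subprobes.

If $h\le e_0$, we estimate $c_{u^{[1]}}$ on $J$ by Theorem~\ref{thm:kms} and let $S=\G$ consist of the shifts with estimate at most $\alpha m$. Otherwise, we start with $\G=\emptyset$ and repeat the following.
\begin{enumerate}
\item Compute $\tilde\tau$ on $J$ with $\tau^{e_0,h+1}\le\tilde\tau\le\alpha\tau^{e_0,h+1}$, using Theorem~\ref{thm:kms} at height $e_0$. Let $S=\{s\in J:\tilde\tau(s)\le2\alpha\theta_h\}$.
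\item If $S\subseteq\spn(\G)$, stop. Otherwise, pick a \emph{candidate} $s\in S\setminus\spn(\G)$ and perform $N$ independent \emph{runs} on it.
\item If at least half of the runs pass, add $s$ to $\G$. Otherwise, $s$ is \emph{refuted}, and the witnesses of its runs become subprobes of $\tau$. Abort at the $\lambda$th refutation.
\end{enumerate}

A \emph{run} on $s$ draws independent powers of two $R_1,\dots,R_b\in[1,b]$, with $\Pr[R_j\ge2^i]=2^{-i}$ for $1\le 2^i\le b$. It sets $\beta_j=\beta/(16R_j)$ and processes the children with $|u_j|>\beta_j$ in order. For child $j$, it calls $\Search(u_j,[s-x,s+x]\cap\Z,m',\beta_j)$ for $m'=x/b,2x/b,4x/b,\dots,x/R_j$, until some call does not fail. Let $m_j$ be the largest budget that failed, or $0$ if there is none. The run ends early in two cases.
\begin{itemize}
\item If all calls for child $j$ fail, the \emph{witness} is the probe of the last call.
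\item Otherwise, if the values $m_j$ seen so far sum to at least $x$, we pick $j$ with probability proportional to $m_j$. The witness is the probe of its call with budget $m_j$.
\end{itemize}
A run that does not end early \emph{passes}.

The recursive calls satisfy the requirement on the tolerance. Their value of $r$ is at most $2x+1+(4N)^{h-1}x\le r$, so their value of $e_0$ is no larger than ours. Along any branch of $\tau$, the radii $Nm'$ of the nodes of positive height sum to at most $r$. So evaluating $\tau$ on $J$ involves only shifts within $r$ of $J$.

\paragraph*{Correctness}
\begin{lemma}\label{lem:search}
W.h.p., every call satisfies the following.
\begin{enumerate}[label=(\roman*)]
\item At all times, $\tau^{e,D+1}(s)\le\theta_D\,c_{u^{[1]}}(s)/m+h\nu$ for all $s$ and all $e_0\le e<h$.
\item The call does not abort.
\item Verified shifts have $c_u(s)\le\beta$. The set $S$ contains every $s\in J$ with $c_{u^{[1]}}(s)\le m$. Every $s\in S$ has $c_W(s)\le\lambda\beta$, where $W$ is the middle third of $u$.
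\item If the call fails, then $\tau^{e,h+1}(s)\ge\theta_h$ for all $s\in J$ and $e\ge e_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $h\le e_0$, the claims follow from Theorem~\ref{thm:kms} and $\alpha m\le\beta$. Let $h>e_0$ and use induction. Fewer than $\lambda$ candidates are verified, by Lemma~\ref{lem:span}(a). So there are at most $2\lambda N$ runs.

(i) Fix $s$ and let $y=c_{u^{[1]}}(s)$. Take $\mu$ from Fact~\ref{fct:basic}(d) and put $\mu_j=\mu(u_j^{[D+1]})$, so that $\sum_j\mu_j\le(2D+3)y$. A witness $\phi$ with label $(u_j,m_j)$ satisfies
\[\phi^{e,D+1}(s')\le c_{u_j^{[D+1]}}(s')/m_j+(h-1)\nu\quad\text{for all }s',\]
by definition if $h-1\le e$ and by induction otherwise. Its term in $\tau^{e,D+1}(s)$ is therefore at most $Z+(h-1)\nu$, where $Z=\min(1,2\mu_j/m_j+y/x)$. Set $Z=0$ for a run that passes.

In the first way of ending early, $\mu_j/m_j\le\sum_i\mu_iR_i/x$. In the second, the random choice of $j$ gives $\E[\mu_j/m_j]\le\sum_i\mu_i/x$. Hence $\E Z=\Oh(y\log n/x)$, even conditioned on all earlier runs. By the Chernoff bound for adapted variables in $[0,1]$, w.h.p.\ the values $Z$ sum to $\Oh(\lambda Ny\log n/x+\log n)$. After division by $\lambda N$, this is at most $\theta_Dy/m+\nu$.

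(ii) Suppose that $\lambda$ candidates are refuted. By Lemma~\ref{lem:span}(a) applied in reverse order, one of them equals $s=g_0+\sum_i(g_i-g_i')$ for candidates $g_0,g_i,g_i'$ picked later. Let $\psi$ be the probe with label $(u,m)$ whose subprobes are the witnesses for $s$. There are at least $N/2$ of them. By (iv), each has value at least $\theta_{h-1}$ within distance $x$ of $s$, with cut height $e_0$ and margin $h$. Thus $\psi^{e_0,h}(s)\ge\theta_{h-1}/(2\lambda)$. On the other hand,
\begin{equation}\label{eq:subadd}
\psi^{e_0,h}(s)\le\psi^{e_0,h+1}(g_0)+\sum_i\big(\psi^{e_0,h+1}(g_i)+\psi^{e_0,h+1}(g_i')\big).
\end{equation}
To see this, descend through $\psi$. In each minimum on the left, use the same signed combination of the minimizers on the right. At height $e_0$, the shifts on the right differ by at most $3r$, and the extra margin is $b^{e_0}\ge3\lambda r$. So Lemma~\ref{lem:span}(b) applies there. Every later candidate belonged to $S$ when it was picked. Hence the right side of~\eqref{eq:subadd} is at most $2\lambda\alpha\theta_h=\theta_{h-1}/(4\lambda)$, a contradiction.

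(iii) Let $s$ be a candidate with $c_u(s)>\beta$, and put $y_j=\min_{|s'-s|\le x}c_{u_j}(s')$. Then $\sum_jy_j>\beta-2bx\ge\frac78\beta$. By induction, a run passes only if $y_j\le\beta_j$ for all $j$. These events are independent, and $\Pr[\beta_j<y_j]\ge\min(1,8y_j/\beta-1/b)$. So a run passes with probability at most $e^{-6}$, and w.h.p.\ $s$ is refuted.

If $c_{u^{[1]}}(s)\le m$, then (i) gives $\tilde\tau(s)\le2\alpha\theta_D$, so $s\in S$. The last claim follows from $S\subseteq\spn(\G)$ and Lemma~\ref{lem:span}(b), because $\lambda|J|\le|u|/b$.

(iv) A failed call has $S=\emptyset$, so $\tau^{e_0,h+1}>2\theta_h$ on $J$. For $e>e_0$, apply (i) with cut height $e_0$ to each subtree $\phi$ of $\tau$ rooted at height $\min(e,h)$. This gives $\phi^{e_0,h+1}\le\phi^{e,h+1}+D\nu$. The inequality propagates to the root, and $D\nu\le\theta_h$.
\end{proof}

\paragraph*{Complexity Analysis}
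Give a call the potential $\Phi=|u|/\beta+|J|+bm$. A probe has $n^{o(1)}$ nodes, and $b^{e_0}=\Ohat(br)$. Each minimum over $s'$ is computed for all shifts by two sweeps. So the call itself takes time $\Ohat(b\Phi)$.

In one run, each child receives $\Oh(\log b)$ calls, and all budgets sum to $\Oh(x)$. A processed child has $2x+1\le2x+|u_j|/\beta_j$, and $\E\sum_j|u_j|/\beta_j=\Ot(|u|/\beta)$. Thus the recursive calls of all runs have expected total potential $\Ohat(\Phi)$. The depth is constant, so the expected total time is $\Ohat(b\Phi)$.

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
For each $h\ge1$, consider the positions of $I$ whose distance from the complement of $I$ lies in $[2b^h,2b^{h+1})$. They are covered by the middle thirds of $\Oh(b)$ blocks $u$ of height $h$ with $u^{[1]}\subseteq I$. Only $\Oh(b)$ positions remain uncovered. We call $\Search(u,J,m,b(16N)^Dm)$ for all these blocks and intersect the sets $S$. By Lemma~\ref{lem:search}(iii) and Fact~\ref{fct:basic}, this is an $(\Ohat(b^2),\Ohat(b^3))$-scanner. Take $D>3/\delta$.
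\end{proof}

\section{From Combiners to Scanners}\label{sec:wrap}

\subsection{Overview}
A \emph{query} is a triple $(I,\sigma,m)$ with an integer \emph{threshold} $m\ge1$. An answer has \emph{ratio} $a$ if it is YES when $c_I(\sigma)\le m$ and NO when $c_I(\sigma)>am$.

We answer queries by a recursion of constant depth and branching $B=n^{\Theta(1)}$. It may spend a factor $B^{\Oh(1)}$ on calls to a less accurate scanner, because that factor is paid only once. The recursive calls must nearly preserve both $|I|/m$ and $m$. The next definition captures these two requirements.

\begin{definition}\label{def:comb}
Let $I$ be split into consecutive intervals $I_1,\dots,I_B$. A \emph{combiner} answers a query $(I,(p,q),\kappa)$ with $\kappa\ge B^{10}$ in time $B^{\Oh(1)}$. It is given \emph{$A$-estimates}: numbers $\tilde c_W(s)\in[c_W(s),\infty]$, for all unions $W$ of consecutive $I_j$ and all $|s-p|\le B\kappa$, such that
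\[\tilde c_W(s)\le2A\,c_W(s)+\kappa/B^3\qquad\text{whenever }c_W(s)\le B\kappa.\]
Its random seed determines \emph{rates} $R_1,\dots,R_B$, which depend on neither the query nor the strings. It may ask \emph{child queries} $(I_j,\sigma',m')$. It has \emph{cost} $\Lambda$ if:
\begin{enumerate}[label=(C\arabic*)]
\item $\E R_j\le\Lambda$, and every query to $I_j$ has $m'\ge\kappa/\min(R_j,B^3)$;
\item the thresholds $m'$ sum to at most $\Lambda\kappa$, and all coordinates of the states $\sigma'$ are within $\Lambda\kappa$ of $p$.
\end{enumerate}
It \emph{turns ratio $a$ into $a'$} if, for any fixed estimates and any fixed table of child answers of ratio $a$, its own answer has ratio $a'$ w.h.p.
\end{definition}

One difficulty remains. A child may be queried at many distant shifts, and we can pay the term $|I_j|/m'$ only a few times. Lemma~\ref{lem:span} lets us move the queries to $\Oh(\log n)$ short ranges of shifts, except in a few children.

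\subsection{The Reduction}
\begin{theorem}\label{thm:wrap}
Let $n^{1/D}\le B\le n$ and $1\le A,\Lambda\le B/10$. Let $1+\eps\le a_0\le\dots\le a_D$. Suppose that there is an $(A,\Theta)$-scanner. Suppose also that, for each $1\le h\le D$, a combiner of cost $\Lambda$ with $A$-estimates turns ratio $(1+2\eps)a_{h-1}$ into $a_h$. Then any $Q$ queries $(I,(p,q),k)$ with common $I$ and $k$, where $|I|\le n$ and $p$ lies in an interval $J$, can be answered with ratio $a_D$ w.h.p.\ in time
\[\Oh\big(\Theta'\cdot(|I|/k+|J|+Qk)\big),\qquad\text{where }\ \Theta'=\Theta\cdot B^{\Oh(1)}(\Lambda A\log n)^{\Oh(D)}.\]
In particular, there is a $(2a_D+1,\Theta')$-scanner.
\end{theorem}

The last claim follows by asking $(I,(s,s),2m)$ for shifts $s\in J$ spaced $\lceil m/2\rceil$ apart.

\paragraph*{The algorithm}
A \emph{context} of height $h$ is a triple $(I,J,\kappa)$, where $|I|\le B^h$ and $\kappa$ is a power of two. It answers queries $(I,(p,q),m)$ with $p\in J$ and $\kappa\le m<2\kappa$, with ratio $a_h$. A context is created when it receives its first query. It has its own random bits and its own child contexts. The input queries go to one context of height $D$.

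A query with $|p-q|>m$ is answered NO. If $\kappa\le B^{10}$, the context reads $X_I$ and the relevant part of $Y$, and answers exactly by Theorem~\ref{thm:lv}. If $\kappa>B^{10}$ and $h=0$, it answers YES, which is valid by Fact~\ref{fct:basic}(b).

Every other context splits $I$ into $B$ nearly equal parts. For every union $W$ of consecutive parts, it runs the scanner on $J$ extended by $2B\kappa$ on both sides. The thresholds double from $\lfloor\kappa/(AB^3)\rfloor$ until they exceed $2B\kappa$. Let $\tilde c_W(s)$ be $A$ times the least threshold at which $s$ is reported, or $\infty$ if there is none. These are $A$-estimates for all queries of the context.

The context draws one seed and runs the combiner with this seed on each query. A child query $(I_j,\sigma',m')$ is routed as follows. Here $\kappa'$ is the threshold of the forwarded query, rounded down to a power of two.

\emph{Short case: $|I|\le B^4\kappa$.} The query goes to the context $(I_j,\{p'\},\kappa')$, where $p'$ is the first coordinate of $\sigma'$.

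\emph{Long case: $|I|>B^4\kappa$.} We split $J$ into at most $1+2B^2|J|/|I|$ \emph{pieces} of length at most $|I|/B^2$. For each piece $J'$, we prepare three things.
\begin{itemize}
\item The set $S=\{s\in J':\tilde c_I(s)\le9A\kappa\}$. A query with $p\in J'\setminus S$ is answered NO at once. This is valid because $c_I(p,q)\le m$ implies $c_I(p)\le4\kappa$.
\item A set $\G\subseteq S$ with $S\subseteq\spn(\G)$ and $|\G|<\lambda$, chosen greedily.
\item For $g\in\G$ and $1<j<B$, a shift $g^{(j)}$ within $9A\kappa$ of $g$ that minimizes $\tilde c_{I_{j-1}\cup I_j\cup I_{j+1}}$. Let $y_j$ be the sum of these minima over $g\in\G$, and let $y_1=y_B=\infty$.
\end{itemize}
Fact~\ref{fct:basic}(d), applied to each $g\in\G$, gives
\begin{equation}\label{eq:y}
\sum_{1<j<B}y_j=\Oh(\lambda A^2\kappa).
\end{equation}
Consider a child query made on behalf of a query with $p\in S$. If $y_j>\eps m'$, it goes unchanged to the \emph{wide} context $(I_j,J'',\kappa')$, where $J''$ extends $J'$ by $2\Lambda\kappa$ on both sides. Otherwise, write $p=g_0+\sum_i(g_i-g_i')$ over $\G$, and let
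\[\Delta=\sum_i\big(g_i^{(j)}-(g_i')^{(j)}\big),\qquad H=2\Lambda+9A\lambda.\]
We forward $(I_j,\sigma'-(\Delta,\Delta),\lfloor(1+\eps)m'\rfloor)$ to the context $(I_j,[g_0-H\kappa,g_0+H\kappa],\kappa')$. By (C2), both coordinates of the new state lie in this range.

\paragraph*{Correctness}
In the last case, the shifts $g_0$ and $g^{(j)}$ differ by at most $r=|I|/B^2+18A\kappa$, and $\lambda r+H\kappa\le|I|/(4B)$. So Lemma~\ref{lem:span}(b) applies with $W'=I_{j-1}\cup I_j\cup I_{j+1}$. It shows that the two substrings of $Y$ selected by $\sigma'$ and $\sigma'-(\Delta,\Delta)$ are at distance at most $y_j\le\eps m'$. An answer of ratio $a_{h-1}$ to the forwarded query is thus an answer of ratio $(1+2\eps)a_{h-1}$ to the original one.

Fix the random bits of all potential contexts in advance. For a given query to a given context, the table of child answers depends on the scanner's output and on the bits of the descendants. It does not depend on the seed of that context. So the guarantee of the combiner applies. Induction on $h$ and a union bound over the $n^{\Oh(1)}$ potential contexts and queries prove correctness.

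\paragraph*{Complexity Analysis}
Fix a height. Let $\mathcal L$ and $\mathcal J$ be the sums of $|I|/\kappa$ and of $|J|$ over the contexts created at that height. Let $\mathcal W$ be the sum of the thresholds of their queries. The work at this height is $\Theta B^{\Oh(1)}(\mathcal L+\mathcal J+\mathcal W)$. We bound the corresponding sums $\mathcal L',\mathcal J',\mathcal W'$ one level below, writing $K$ for a suitable factor $(\Lambda A\log n)^{C}$ with $C$ absolute. The seed of a context is independent of the event that the context is created.

By (C2), $\mathcal W'\le2\Lambda\mathcal W$. In the short case, each child query adds at most $1$ to $\mathcal J'$ and at most $2B^7$ to $\mathcal L'$.

Now consider a piece in the long case. Child $j$ gets a wide context only if $\kappa/R_j<y_j/\eps$. By Markov's inequality, this has probability at most $\Lambda y_j/(\eps\kappa)$. There are $\Oh(\log n)$ values of $\kappa'$, so by~\eqref{eq:y} the piece has at most $K$ wide contexts in expectation. Each of them contributes $|J'|$ to $\mathcal J'$. Apart from this, a query creates $\Oh(B\log n)$ contexts, and each contributes $\Oh(H\kappa)$.

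For each $\kappa'$, the piece has at most $\lambda$ contexts in child $j$, and $\kappa'\ge\kappa/(2R_j)$. So the piece adds at most $\sum_j4\lambda R_j|I_j|/\kappa$ to $\mathcal L'$, which is at most $K|I|/\kappa$ in expectation. Altogether,
\[\E\mathcal J'\le K\,\E[\mathcal J+B\mathcal W],\qquad \E\mathcal L'\le K\,\E[\mathcal L+B^2\mathcal J+B^7\mathcal W].\]
Hence the expectation of $\mathcal L+B^2\mathcal J+B^7\mathcal W$ grows by a factor $\Oh(K)$ per level. This proves Theorem~\ref{thm:wrap}.\qed

\section{A Combiner for a Polylogarithmic Gap}\label{sec:polylog}

This combiner is precision sampling on the tree of~\cite{AKO10}, with one addition. Before we examine a sampled child, we try to dismiss it by a test with a larger gap. Few children survive this test, which gives (C2).

\begin{lemma}\label{lem:polylog}
Let $z\ge16$ be an integer constant, $F=\lceil\log n\rceil$, $b=F^z$, and $B=b^d=n^{\Theta(1)}$. For all $a,A\ge1$ with $\Lambda:=B^{8/z}(5AF)^z\le B$, there is a combiner of cost $\Lambda$ with $A$-estimates that turns ratio $a$ into $\Oh(a+bF)$.
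\end{lemma}

\paragraph*{The algorithm}
Build a complete $b$-ary tree on $I_1,\dots,I_B$, and identify each node with its interval. Let $\xi=1/F$ and $N=F^4$. Let $i^*$ be the least integer with $F^{i^*}\ge5A$. For each internal node $u$ and each child $u_j$, the seed contains $N$ independent \emph{samples} $(j,t)$, with $t$ uniform in $\{2l/(bF):1\le l\le bF\}$.

We define $\Test_i(u,s,x)$ for a \emph{stage} $i\le i^*$ and a \emph{level} $x$. If $i=i^*$, it accepts iff $\tilde c_u(s)\le5Ax$. Otherwise, at a leaf, it accepts iff the child query $(u,(s,s),\lceil2x\rceil)$ returns YES. At an internal node, say that child $j$ \emph{passes $(i',y)$} if $\Test_{i'}(u_j,s',(1+\xi)y)$ accepts for some $s'\in s+\lfloor\xi y\rfloor\Z$ with $|s'-s|\le x$. Then:
\begin{enumerate}
\item A sample $(j,t)$ is \emph{suspect} if $j$ does not pass $(i+1,tx/F)$. Reject if more than $NF$ samples are suspect.
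\item A suspect sample is \emph{bad} if $j$ does not pass $(i,tx)$. Accept iff at most $(1+\xi)N/2$ samples are bad.
\end{enumerate}
The combiner answers YES iff $|p-q|\le\kappa$ and $\Test_0(I,p,\kappa)$ accepts. All levels lie in $[\kappa/B^2,3^d\kappa]$, and all shifts are within $3^d\kappa$ of $p$.

\paragraph*{Correctness}
Let $a_0=3a$ and $a_h=(1+7\xi)a_{h-1}+2b$, so that $a_d=\Oh(a+bF)$. We show that w.h.p.\ every test at height $h$ accepts if $\min_{q'}c_u(s,q')\le x$ and rejects if $c_u(s)>F^ia_hx$. This is clear at leaves and for $i=i^*$.

Given the samples at the proper ancestors of $u$, only $n^{\Oh(1)}$ tests at $u$ are possible. So it suffices to consider one test. We use
\[\min(1,y/2)-\xi/b\le\Pr[t<y]\le y/2.\]

Suppose that a path from shift $s$ has costs $y_j$ in the children, with $\sum_jy_j\le x$. Round its entry shift in $u_j$ towards $s$. By induction, $j$ passes $(i',y)$ whenever $y\ge y_j$. So suspect samples have $tx<Fy_j$, and bad samples have $tx<y_j$. The expected numbers of samples with these properties are at most $NF/2$ and $N/2$. Since $\xi^2N=F^2$, the Chernoff bound shows that the test accepts w.h.p.

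Now suppose that $c_u(s)>F^ia_hx$, and put
\[y_j=\frac{\min_{|s'-s|\le x}c_{u_j}(s')}{(1+\xi)F^ia_{h-1}}.\]
The numerators sum to at least $c_u(s)-2bx$, so $\sum_jy_j\ge(1+5\xi)x$. By induction, every sample with $tx<y_j$ is suspect and bad. The expected number of such samples is at least $(1+3\xi)N/2$, so the test rejects w.h.p.

\paragraph*{Complexity Analysis}
Give each tree edge the value $\max F/t$, taken over its samples. This value has expectation $\Oh(NF\log(bF))\le F^6$. Let $R_j$ be the product of these values on the path to leaf $j$. Then $\E R_j\le B^{6/z}$, and (C1) holds.

Deciding whether a child passes takes tests of total level $\Oh(Fx)$. So a test of level $x$ calls tests of total level at most $F^7x$ in its own stage and at most $bF^7x$ in the next stage. The stage increases at most $i^*$ times on any branch. Hence the total level at any depth is at most $(2F^7)^db^{i^*}\kappa\le\Lambda\kappa/3$. This gives (C2). It also gives the time bound, because every level is at least $\kappa/B^2$.\qed

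\begin{remark}\label{rem:plain}
We may omit Step 1 and treat every sample as suspect. Then only stage $0$ is used, and no estimates are needed. The ratio is unchanged, and (C1) holds with $\Lambda=B^{6/z}$. We lose (C2).
\end{remark}

\section{A Combiner for Gap $1+\eps$}\label{sec:fine}

\begin{theorem}\label{thm:fine}
Let $M=\lfloor d^{0.01}\rfloor$ and $B=M^d=n^{\Theta(1)}$. Let $1\le a\le\log^{\Oh(1)}n$ and $1\le A\le a\log^{0.005}n$. There is a combiner of cost $n^{o(1)}$ with $A$-estimates that turns ratio $a$ into $(1+11\eps)a$.
\end{theorem}

\subsection{Overview}
We arrange the children in an $M$-ary tree and derive an upper bound $P$ on every cost from the estimates. At most nodes, an optimal alignment changes its shift in proportion to $P$, which confines it to a narrow band (Section~\ref{sec:straight}). It follows that a short list of leaf states covers nearly all of the alignment (Section~\ref{sec:list}). We then define ideal tables that improve $P$ over $T\ll d$ passes (Section~\ref{sec:tables}). A table depends on the current pass of its children only through averages. This lets us estimate it with small rates (Section~\ref{sec:est}).

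We have $d=\Theta(\log n/\log\log n)$ and $5A\le Ma$. Set
\[\eta=d^{-0.2},\qquad T=\lceil d^{0.95}\rceil,\qquad\rho=1/(ad^2)=d^{-\Oh(1)}.\]
Note that $(\log d)^{\Oh(d)}d^{\Oh(T)}=n^{o(1)}$.

\subsection{Straight Sequences}\label{sec:straight}
If $|p-q|>\kappa$, we answer NO. Let $g=\lfloor\kappa/B^2\rfloor$ and $\Omega=\{s\in p+g\Z:|s-p|\le\kappa\}$. For $y\ge g$, let $\Omega_y=\Omega\cap(p+2^eg\Z)$, where $e$ is the largest integer with $2^eg\le y$. All rounding is towards $p$. From now on, states lie in $\Omega^2$. The \emph{root state} $\sigma^*$ is $(p,q)$ rounded to $\Omega^2$.

Let $\varphi=\eps\kappa/B$. For a leaf $j$, define
\[P_j(s,s')=\varphi+\min_{s''\in\Omega}\big(\tilde c_{I_j}(s'')+|s-s''|+|s'-s''|\big).\]
For a union of consecutive leaves, $P$ is the min-plus product of their tables over $\Omega$. We write $P_v$ for a node $v$, and $P_{\le j}$ for the union of its first $j$ children $v_1,\dots,v_j$. These tables are $1$-Lipschitz in each coordinate and are at least the true costs. The \emph{slope} of $\sigma=(s,s')$ at $v$ is $(s'-s)/P_v(\sigma)\in[-1,1]$.

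\begin{definition}
Let $\sigma$ have slope $\theta$ at an internal node $v$, and let $P=P_v(\sigma)$. A sequence $s_0,\dots,s_M\in\Omega$ with $(s_0,s_M)=\sigma$ is \emph{straight} if $|\theta|\le1-\eps/3$,
\[\sum_{j=1}^MP_{v_j}(s_{j-1},s_j)\le2P,\qquad\text{and}\qquad|s_j-s_0-\theta P_{\le j}(s_0,s_j)|\le4\eta P\quad\text{for }1\le j\le M.\]
\end{definition}

The \emph{scale} of a state $(s,s')$ at a node $v$ is the power of two $x$ with $x\le P_v(s,s')<2x$. If its slope is $\theta$, its \emph{cell} is $(v,x,\lfloor s/(\eta x)\rfloor,\lfloor\theta/\eta\rfloor)$.

\begin{lemma}\label{lem:close}
Straight sequences for states in one cell of scale $x$ differ by $\Oh(\eta x)$ in each coordinate.
\end{lemma}
\begin{proof}
Take sequences $(s_j)$ and $(s_j')$ with slopes $\theta$ and $\theta'$. The function $\psi(s)=s-s_0-\theta P_{\le j}(s_0,s)$ increases at rate at least $\eps/3$, and $|\psi(s_j)|\le8\eta x$. Moreover,
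\[|\psi(s_j')|\le8\eta x+2|s_0-s_0'|+|\theta-\theta'|\,P_{\le j}(s_0',s_j')\le14\eta x.\]
Hence $|s_j-s_j'|\le66\eta x/\eps$.
\end{proof}

\paragraph*{The reference path}
For the analysis of a YES instance, fix an optimal path and round its shifts at the leaf boundaries to $\Omega$. This gives a state $\sigma_v$ at each node, with $\sigma^*$ at the root. Let $\theta_v$ be its slope, and let $\bar P_v=P_v(\sigma_v)$. The leaf costs $c_j=c_{I_j}(\sigma_j)$ sum to at most $\kappa+2Bg\le(1+\eps)\kappa$.

Put $w_j=(1+\eps)ac_j+2\varphi$. Let $w_v$ be the sum of $w_j$ below $v$, and let $w$ be the total. Since $c_{I_j}(s)\le2c_{I_j}(s,s')$, we have $\bar P_j\le5Ac_j+2\varphi\le Mw_j$. Therefore
\begin{equation}\label{eq:w}
w\le(1+5\eps)a\kappa\qquad\text{and}\qquad\bar P_v\le Mw_v\quad\text{for every node }v.
\end{equation}
Accordingly, the combiner answers NO if $P_{\rm root}(\sigma^*)>2Ma\kappa$, and YES if $P_{\rm root}(\sigma^*)\le\kappa$. We assume that neither happens.

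Call $v$ \emph{settled} if $\bar P_v\le(1+\eps)w_v$, and \emph{live} if neither $v$ nor any ancestor is settled. At a live node, the reference shifts stay within $w_v<\bar P_v$ of the first one, and $|\theta_v|\le1-\eps/2$. For an internal node, define
\[e_v=\sum_j\bar P_{v_j}-\bar P_v\ge0,\qquad \mathrm{var}_v=\sum_j\bar P_{v_j}(\theta_{v_j}-\theta_v)^2.\]
Call $v$ \emph{regular} if $e_v+\mathrm{var}_v\le\eta^2\bar P_v$. The next lemma adapts the variance argument of~\cite{OAI26}.

\begin{lemma}\label{lem:var}
We have $\sum_v(e_v+\mathrm{var}_v)\le3Mw$. At a live regular node, the reference shifts $s_0,\dots,s_M$ at the boundaries of the children form a straight sequence. The sequence stays straight if each shift is moved by $\Oh(\rho\bar P_v)$ within $\Omega$.
\end{lemma}
\begin{proof}
The sum $\sum_ve_v$ telescopes to at most $\sum_{\text{leaves}}\bar P_j\le Mw$. Since $\sum_j\bar P_{v_j}\theta_{v_j}=\bar P_v\theta_v$,
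\[\mathrm{var}_v=\sum_j\bar P_{v_j}\theta_{v_j}^2-\bar P_v\theta_v^2+\theta_v^2e_v.\]
Telescoping again gives $\sum_v\mathrm{var}_v\le2Mw$.

At a regular node, the Cauchy--Schwarz inequality gives
\[\Big|s_j-s_0-\theta_v\sum_{i\le j}\bar P_{v_i}\Big|\le\sqrt{\mathrm{var}_v(\bar P_v+e_v)}\le\sqrt2\,\eta\bar P_v.\]
Also $0\le\sum_{i\le j}\bar P_{v_i}-P_{\le j}(s_0,s_j)\le e_v$, because $\bar P_v\le P_{\le j}(s_0,s_j)+\sum_{i>j}\bar P_{v_i}$. So the three conditions for straightness hold with the stronger bounds $1-\eps/2$, $(1+\eta^2)\bar P_v$, and $2\eta\bar P_v$. The perturbation changes the slope by $\Oh(\rho)$ and each table value by $\Oh(\rho\bar P_v)$. This fits in the slack.
\end{proof}

\subsection{A Short List of Leaf States}\label{sec:list}
For a state $\sigma$ at $v$, let $\hat\sigma$ be $\sigma$ with both coordinates rounded to $\Omega_{\rho P_v(\sigma)}$. The \emph{net} $\mathcal N_v$ is the set of all $\hat\sigma$. We have $\|\sigma-\hat\sigma\|_1\le2\rho P_v(\sigma)$. Every $\sigma'\in\mathcal N_v$ has coordinates in $\Omega_{\rho P_v(\sigma')/2}$.

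A \emph{step} goes from $(v,\sigma)$ to $(v_j,\sigma')$, where $P_{v_j}(\sigma')\le MP_v(\sigma)$ and the first coordinates differ by at most $P_v(\sigma)$. The step is \emph{straight} if the slopes differ by at most $\eta$ and $\sigma'=(s_{j-1},s_j)$ in some straight sequence for $\sigma$. We \emph{list} the pair $(j,\hat\sigma)$ if the leaf state $(j,\sigma)$ is reachable from the root state by steps of which at most $T$ are not straight. Testing whether a step is straight is a shortest-path problem, so the list is computable in time $B^{\Oh(1)}$.

\begin{lemma}\label{lem:list}
The listed pairs satisfy $\sum P_j(\sigma)^2\le n^{o(1)}\kappa^2$. In a YES instance, the live leaves for which $(j,\hat\sigma_j)$ is not listed satisfy $\sum\bar P_j=o(w)$.
\end{lemma}
\begin{proof}
Give a cell of scale $x$ the weight $x^2$, and consider the straight steps leaving one cell. By Lemma~\ref{lem:close}, all straight sequences for this cell are close to any one of them. So the steps into $v_j$ have $P_{v_j}(\sigma')\le y_j$, for numbers with $\sum_jy_j\le4x+\Oh(M\eta x)=\Oh(x)$. Their first coordinates lie in an interval of length $\Oh(\eta x)$, and their slopes lie in an interval of length $3\eta$. Thus they reach $\Oh(x/x')$ cells of each scale $x'\le y_j$. The total weight of these cells is $\Oh(\sum_jxy_j)=\Oh(x^2)$.

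Arbitrary steps reach cells of total weight $\Oh(M^3x^2/\eta^2)\le dx^2$. There are at most $2^d$ ways to place the non-straight steps on a branch. So the reachable leaf cells have total weight at most $2^{\Oh(d)}d^T(2Ma\kappa)^2$. Each cell contributes $\Oh(\rho^{-2})$ listed pairs. This proves the first claim.

The reference states on the branch to a live leaf are joined by steps. The step from $v$ to $v_j$ is straight unless $v$ is irregular or $|\theta_{v_j}-\theta_v|>\eta$. By Lemma~\ref{lem:var}, the sum of $\bar P_v$ over irregular nodes is at most $3Mw/\eta^2$. The same bound holds for the sum of $\bar P_{v_j}$ over edges of the second kind. Live nodes have $w_v\le\bar P_v$. Hence the live leaves with more than $T$ non-straight steps have $\sum w_j\le6Mw/(\eta^2T)$. By~\eqref{eq:w}, they have $\sum\bar P_j\le6M^2w/(\eta^2T)=o(w)$.
\end{proof}

\subsection{The Ideal Tables}\label{sec:tables}
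We need a regret bound for losses that decrease over time.

\begin{lemma}\label{lem:regret}
Let $\A$ be a finite set, and let $\ell_0\ge\ell_1\ge\dots\ge\ell_T$ be functions $\A\to[0,3]$ with $\max\ell_t-\min\ell_t\le\omega$. Put $z_t=\ell_{t-1}-\ell_t-\min(\ell_{t-1}-\ell_t)$. For $\gamma>0$, define distributions on $\A$ by
\[\pi_t\ \propto\ \exp\Big(-\gamma\sum_{i=0}^{t-1}\ell_i\Big)\prod_{i=1}^{t-1}(1+\gamma z_i).\]
Then every $\mathbf s\in\A$ satisfies $\sum_{t=1}^T\big(\langle\pi_t,\ell_t\rangle-\ell_t(\mathbf s)\big)\le\frac{\ln|\A|}\gamma+3\gamma\omega$. Moreover, an arbitrary perturbation of $\ell_0,\dots,\ell_{t-1}$ by at most $\zeta$ changes $\pi_t$ by $\Oh(\gamma T\zeta)$ in the $1$-norm.
\end{lemma}
\begin{proof}
Let $Z_t'$ be the normalizing constant of $\pi_t$. Let $Z_t=Z_t'(1+\gamma\langle\pi_t,z_t\rangle)$ and $Z_0=|\A|$. Then $Z_{t-1}=Z_t'\langle\pi_t,e^{\gamma\ell_{t-1}}\rangle\ge Z_t'e^{\gamma\langle\pi_t,\ell_{t-1}\rangle}$. Hence
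\[\ln Z_T\le\ln|\A|-\gamma\sum_t\langle\pi_t,\ell_{t-1}-z_t\rangle.\]
Keeping only the term of $\mathbf s$ in $Z_T$ gives
\[\ln Z_T\ge-\gamma\sum_t(\ell_{t-1}-z_t)(\mathbf s)-\frac{\gamma^2}2\sum_tz_t(\mathbf s)^2.\]
The function $\ell_{t-1}-z_t$ differs from $\ell_t$ by a constant. Also $0\le z_t\le\min(2\omega,\ell_{t-1}-\ell_t)$, so $\sum_tz_t(\mathbf s)^2\le6\omega$. This proves the regret bound.

Under a perturbation, each $z_i$ stays nonnegative and moves by at most $4\zeta$. So the logarithm of each unnormalized weight moves by at most $5\gamma T\zeta$.
\end{proof}

For $0\le t\le T$, we define a table $H_t(v,\cdot)$ on $\mathcal N_v$, starting from $H_0=P_v$. We extend it to all states by
\begin{equation}\label{eq:V}
V_t(v,\sigma)=\min\Big(P_v(\sigma),\ \min_{\sigma'\in\mathcal N_v}\big(H_t(v,\sigma')+2\|\sigma-\sigma'\|_1\big)\Big).
\end{equation}
This extension is $2$-Lipschitz. Only net points within $P_v(\sigma)/2$ of $\sigma$ matter in~\eqref{eq:V}. They satisfy $\frac12\le P_v(\sigma')/P_v(\sigma)\le\frac32$, so there are $\Oh(\rho^{-2})$ of them.

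Now let $t\ge1$, $\sigma\in\mathcal N_v$, and $P=P_v(\sigma)$.

\emph{Leaves.} If $(j,\sigma)$ is not listed, let $H_t(j,\sigma)=P$. Otherwise, take a geometric sequence of integer thresholds $m$ from $\lceil P/(4aM)\rceil$ to $\lceil P/a\rceil$, with consecutive ratios at most $1+\eps$. Let $H_t(j,\sigma)$ be the minimum of $P$ and of all $am$ for which $(I_j,\sigma,m)$ is answered YES. For a listed pair,
\begin{equation}\label{eq:leaf}
c_{I_j}(\sigma)\le H_t(j,\sigma)\le\max\big((1+\eps)a\,c_{I_j}(\sigma),\ P/(2M)\big).
\end{equation}

\emph{Internal nodes.} An \emph{action} is a sequence $\mathbf s=(s_0,\dots,s_M)$ with $(s_0,s_M)=\sigma$ and $\sum_jP_{v_j}(s_{j-1},s_j)\le2MP$, whose inner points lie in $\Omega_{\rho P}$ within $2P$ of $s_0$. There are $\Oh(1/\rho)^M=n^{o(1)}$ actions. The loss of an action is
\[\ell_t(\mathbf s)=\sum_{j=1}^M\max\big(\rho P,\ V_t(v_j,(s_{j-1},s_j))\big).\]
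The \emph{band} $\A$ is the set of straight actions. Let $\pi_t$ be the distribution of Lemma~\ref{lem:regret} on $\A$, for the losses $\ell_t/P$ and $\gamma=d^{0.1}$. Define
\begin{equation}\label{eq:H}
H_t(v,\sigma)=\min\Big(H_{t-1}(v,\sigma),\ \min_{\text{actions }\mathbf s}\ell_{t-1}(\mathbf s),\ \langle\pi_t,\ell_t\rangle\Big),
\end{equation}
omitting any term over an empty set.

All tables are nonincreasing in $t$. By induction and Fact~\ref{fct:basic}(b), they are at least the true costs. By Lemma~\ref{lem:close}, the losses $\ell_t/P$ on the band satisfy the hypothesis of Lemma~\ref{lem:regret} with $\omega=\Oh(M\eta)$. So the regret for the losses $\ell_t$ is $\Oh(M\log d/\gamma+\gamma M\eta)P\le d^{-0.08}P$. Lemma~\ref{lem:close} also gives
\begin{equation}\label{eq:band}
\sum_{j=1}^M\max_{\mathbf s\in\A}P_{v_j}(s_{j-1},s_j)\le3P.
\end{equation}

\begin{lemma}\label{lem:ideal}
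In a YES instance, $V_T({\rm root},\sigma^*)\le(1+8\eps)a\kappa$.
\end{lemma}
\begin{proof}
Let $S_v=\sum_{t=1}^TV_t(v,\sigma_v)$. We always have $S_v\le T\bar P_v$, so settled nodes have $S_v\le(1+\eps)Tw_v$. If $(j,\hat\sigma_j)$ is listed, then~\eqref{eq:w} and~\eqref{eq:leaf} give $S_j\le T(w_j+\Oh(a\rho\bar P_j))$.

At a live internal node, round the reference shifts to obtain an action $\mathbf s$ for $\hat\sigma_v$. It is an action because $\sum_j\bar P_{v_j}\le Mw_v\le M\bar P_v$. For all $t$,
\[V_t(v,\sigma_v)\le H_t(v,\hat\sigma_v)+4\rho\bar P_v,\qquad\ell_t(\mathbf s)\le\sum_jV_t(v_j,\sigma_{v_j})+\Oh(M\rho\bar P_v).\]
If $v$ is regular, then $\mathbf s$ is in the band by Lemma~\ref{lem:var}, and we use the third term of~\eqref{eq:H}. Otherwise we use the second term, which lags by one pass. In both cases,
\[S_v\le\sum_jS_{v_j}+\Oh(TM\rho\bar P_v)+\begin{cases}2d^{-0.08}\bar P_v&\text{if $v$ is regular,}\\ \bar P_v+e_v&\text{otherwise.}\end{cases}\]
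Sum over the live nodes. We have $\sum_v\bar P_v\le(d+1)Mw$ by~\eqref{eq:w}. Lemma~\ref{lem:var} bounds the irregular nodes, and Lemma~\ref{lem:list} bounds the unlisted leaves. We obtain
\[\frac{S_{\rm root}}T\le(1+\eps+o(1))w+\Oh\Big(aM\rho+dM^2\rho+\frac{d^{0.92}M}T+\frac M{\eta^2T}\Big)w\le(1+2\eps)w.\]
Finally, $V_T({\rm root},\sigma^*)\le S_{\rm root}/T$ by monotonicity, and~\eqref{eq:w} completes the proof.
\end{proof}

\subsection{Estimating the Tables}\label{sec:est}
Let $r=\lceil\log d\rceil$ and $\|Z\|_r=(\E|Z|^r)^{1/r}$. The maximum of $d^{\Oh(1)}$ variables, each of $r$-norm at most $y$, has $r$-norm $\Oh(y)$. We also use Rosenthal's inequality~\cite{JSZ85}: independent centered variables $Z_i$ satisfy
\[\Big\|\sum_iZ_i\Big\|_r\le\Oh(r)\cdot\max\Big(\Big(\sum_i\E Z_i^2\Big)^{1/2},\ \Big(\sum_i\E|Z_i|^r\Big)^{1/r}\Big).\]

\begin{lemma}\label{lem:est}
For every node $v$ of height $h$, every $t\le T$, and every integer $i\ge0$, there is a randomized estimator $\hat H$ with
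\[\|\hat H(\sigma)-H_t(v,\sigma)\|_r\le2^{-i}P_v(\sigma)\qquad\text{for all }\sigma\in\mathcal N_v.\]
Its seed does not depend on the query or the strings. The seed determines numbers $R_j$ for the leaves below $v$, with $\E R_j\le16^i(\log d)^{4h}d^{\Oh(t)}$. The value $\hat H(\sigma)$ depends on a leaf entry $H_1(j,\sigma')$ only if $P_j(\sigma')\ge P_v(\sigma)/R_j$.
\end{lemma}
\begin{proof}
We call $i$ the \emph{precision}. At leaves and for $t=0$, we use the exact value with $R_j=1$. Otherwise we use induction on $h+t$, writing $16^i\mathcal R(h,t)$ for a bound on $\E R_j$, with $\mathcal R$ nondecreasing.

Plug an estimator of precision $l$ into~\eqref{eq:V}, using only the net points that matter. This estimates $V_t(v,\sigma)$ with error $\Oh(2^{-l}P_v(\sigma))$ in $r$-norm, and it doubles the rates. All estimators below have independent seeds, which are shared by the states of $v$. Fix $\sigma\in\mathcal N_v$ and let $P=P_v(\sigma)$. A child state $\sigma'$ with $P_{v_j}(\sigma')\le\rho P$ contributes exactly $\rho P$ to a loss. So we need only child states with $\rho P<P_{v_j}(\sigma')\le2MP$, and $d^{\Oh(1)}$ of them occur in actions.

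\emph{Earlier passes.} Estimate $H_{t-1}(v,\cdot)$, and $V_{t'}(v_j,\cdot)$ for all $j$ and $t'<t$, with precision $i+\Oh(\log d)$. This gives the first two terms of~\eqref{eq:H} with error at most $2^{-i}P/4$ each. By Lemma~\ref{lem:regret}, it also gives a distribution $\hat\pi$ with $\|\langle\hat\pi-\pi_t,\ell_t\rangle\|_r\le2^{-i}P/4$. These calls contribute $d^{\Oh(1)}16^i\mathcal R(h,t-1)$ to the expected rate of a leaf.

\emph{The current pass.} Condition on $\hat\pi$, and let $\mu_j$ be the distribution of $(s_{j-1},s_j)$ under it. It remains to estimate
\[\langle\hat\pi,\ell_t\rangle=\sum_j\sum_{\sigma'}\mu_j(\sigma')\max\big(\rho P,V_t(v_j,\sigma')\big).\]
We add the terms with $P_{v_j}(\sigma')\le\rho P$ exactly and omit them below. Put $\chi_j(\sigma')=P_{v_j}(\sigma')/(3P)$, and let $\chi_j^*$ be its maximum over the band. By~\eqref{eq:band}, $\sum_j\chi_j^*\le1$.

Let $L=i+C_0$ for a large constant $C_0$. For each $0\le l\le L$, repeat the following $N_l=r^28^{L-l}$ times for every child $j$. Draw a uniform $U\in(0,1]$. Draw estimators $\hat V^l$ and $\hat V^{l-1}$ of $\max(\rho P,V_t(v_j,\cdot))$ with precisions $l$ and $l-1$, where $\hat V^{-1}=0$. Form
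\[Z=\sum_{\sigma'}\mu_j(\sigma')\,\frac{\mathbf 1[U\le\chi_j(\sigma')]}{\chi_j(\sigma')}\,\big(\hat V^l(\sigma')-\hat V^{l-1}(\sigma')\big).\]
Our estimate is the sum of $Z/N_l$ over all $l$, all repetitions, and all children.

The expectations telescope over $l$, so the bias is $\Oh(2^{-L}P)$ by~\eqref{eq:band}. Given $U$, the variable $Z$ has $r$-norm $\Oh(2^{-l}P)$, and it vanishes unless $U\le\chi_j^*$. Hence $\E|Z|^{r'}\le\chi_j^*\cdot\Oh(2^{-l}P)^{r'}$ for $r'\in\{2,r\}$. By Rosenthal's inequality, the centered contribution of index $l$ has $r$-norm
\[\Oh\big(r2^{-l}P/\sqrt{N_l}\big)=\Oh\big(2^{-L}P\cdot2^{-(L-l)/2}\big).\]
The total error of this part is $\Oh(2^{-L}P)\le2^{-i}P/4$. Together with the earlier passes, this gives the claimed accuracy.

A repetition uses only child states with $P_{v_j}(\sigma')\ge\max(3U,\rho)P$. So it multiplies the rates of its estimators by at most $2/\max(3U,\rho)$. This factor does not depend on $\sigma$, and its expectation is $\Oh(\log d)$. Define $R_j$ as the sum of the resulting rates over all calls. Since $\sum_lN_l16^l=\Oh(r^216^i)$, it suffices that
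\[\mathcal R(h,t)\ge\Oh(\log^3d)\,\mathcal R(h-1,t)+d^{\Oh(1)}\mathcal R(h,t-1).\]
This holds for $\mathcal R(h,t)=(\log d)^{4h}d^{Ct}$ with a large constant $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fine}]
A \emph{trial} draws the seed of Lemma~\ref{lem:est} for the root, with $t=T$ and $i=\Oh(\log d)$. We choose $i$ so that the resulting estimate of $V_T({\rm root},\sigma^*)$ has error at most $\eps a\kappa$ with probability at least $0.9$. Then $\E R_j=n^{o(1)}$.

Since $P_{\rm root}(\sigma^*)>\kappa$, the trial needs child queries only for the listed pairs with $P_j(\sigma)\ge\kappa/(2R_j)$. By Markov's inequality and Lemma~\ref{lem:list}, their thresholds have expected sum
\[\sum_{\text{listed}}\Oh(P_j(\sigma))\cdot\Pr\Big[R_j\ge\frac{\kappa}{2P_j(\sigma)}\Big]\le\frac{n^{o(1)}}\kappa\sum_{\text{listed}}P_j(\sigma)^2\le n^{o(1)}\kappa.\]
If the sum exceeds ten times this bound, the trial asks nothing and returns $\infty$.

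We take the median of $\Oh(\log n)$ trials and answer YES iff it is at most $(1+9\eps)a\kappa$. W.h.p.\ the median is within $\eps a\kappa$ of $V_T({\rm root},\sigma^*)$, which is at least $c_I(p,q)-g$. By Lemma~\ref{lem:ideal}, the answer has ratio $(1+11\eps)a$.

Property (C2) holds by construction. Every threshold is at least $P_j(\sigma)/(4aM)\ge\kappa/B^3$. So (C1) holds if we take as the rate of $I_j$ the sum of $8aMR_j$ over the trials. The number of estimators obeys the recurrence for $\mathcal R$ with an extra factor $M$ per level, so it is at most $Bn^{o(1)}$. Each one handles $\Oh(B^4)$ states, and numbers with $\log^{\Oh(1)}n$ bits suffice. The running time is thus $B^{\Oh(1)}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:assembly}

\emph{First round.} Start from the $(n^{\delta_0},n^{\delta_0})$-scanner of Theorem~\ref{thm:weak}. Apply Theorem~\ref{thm:wrap} with $a_0=2$, the combiner of Lemma~\ref{lem:polylog}, and the least admissible $B\ge n^{1/D}$. The resulting scanner has ratio $\Oh(\log^{z+1}n)$. Its overhead is at most $n^{C(1/D+1/z+zD\delta_0)+o(1)}$ for an absolute constant $C$. Choose $D$ and $z$ large and then $\delta_0$ small, so that $A,\Lambda\le B/10$ and the overhead is at most $n^{\delta/2}$.

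\emph{Later rounds.} Suppose that we have an $(A,\Theta)$-scanner with $A\le\log^{\Oh(1)}n$. Apply Theorem~\ref{thm:wrap} with a new depth $D'$, an accuracy $\eps'$, and the combiner of Theorem~\ref{thm:fine}. The least admissible $B\ge n^{1/D'}$ is $n^{1/D'+o(1)}$. We take
\[a_0=\max\big(1+\eps',\ A/\log^{0.005}n\big),\qquad a_h=(1+11\eps')(1+2\eps')a_{h-1}.\]
The new scanner has ratio $\Oh(1+A/\log^{0.005}n)$ and overhead $\Theta n^{C/D'+o(1)}$. After $200(z+1)$ such rounds, the ratio is $\Oh(1)$.

In one more round, we have $a_0=1+\eps'$ and $a_{D'}=(1+\eps')^{\Oh(D')}$. We use this round to answer the single query $([0\dd|X|),(0,|Y|-|X|),k)$. Choose $D'$ so large that all later rounds together contribute a factor of at most $n^{\delta/2}$. Then choose $\eps'$ so small that $a_{D'}\le1+\eps$. The running time is $\Oh(n^\delta(n/k+k))$.\qed

\section{Non-Adaptive Query Complexity}\label{sec:na}

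The rates of a combiner do not depend on the strings. If we give up sublinear time, we can therefore fix all contexts before reading anything. The next lemma contains the second part of Theorem~\ref{thm:na}.

\begin{lemma}\label{lem:asym}
Let $\eps,\delta>0$ be constants, let $|I|\le n$, and let $k\ge1$. One can draw a set $Q\subseteq I$, independently of the strings, with $\E|Q|\le n^\delta|I|/k$ and the following property. W.h.p., all queries $(I,\sigma,m)$ with $m\ge k$ can be answered with ratio $1+\eps$ from $Y$ and the characters of $X$ in $Q$.
\end{lemma}
\begin{proof}
We follow the rounds of Section~\ref{sec:assembly} with three changes.
\begin{itemize}
\item A context is a pair $(I,\kappa)$ that serves all shifts. Child queries are forwarded unchanged.
\item The first round uses the combiner of Remark~\ref{rem:plain}, which needs no estimates.
\item Later rounds obtain their estimates by sending queries $(W,(s,s),m)$ to contexts of the preceding round.
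\end{itemize}
The proof of correctness is unchanged.

We start with one context for each relevant power of two $\kappa>k/2$. Recursively, we create all contexts needed for estimates and all child contexts permitted by (C1). They form a forest of constant depth that depends only on the seeds. Along each edge, $\kappa$ drops by a factor of at most $B^{\Oh(1)}$.

Call $|I|/\kappa$ the \emph{size} of a context. The children of a context in its own round have expected total size at most $4\Lambda$ times its size. Its children in the preceding round have total size at most $B^{\Oh(1)}$ times its size. We choose the parameters in the same order as in Section~\ref{sec:assembly}, so that the expected total size of all contexts is at most $n^{\delta/2}|I|/k$ and $B^{10}\le n^{\delta/2}$ in every round. The strings are accessed only by contexts with $\kappa\le B^{10}$. In $X$, such a context reads only its own interval, whose length is at most $B^{10}$ times its size.
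\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:na}]
We sample $X$ at thresholds above $\sqrt k$ and exchange the roles of the strings below $\sqrt k$. If $k\le n^{6\delta}$, we read everything. Otherwise, build the forest of Lemma~\ref{lem:asym} for $I=[0\dd|X|)$, with parameters such that $\kappa$ drops by a factor of at most $n^\delta$ along each edge. Cut every branch at its first context $(I',\kappa)$ with $\kappa\le\sqrt k$. This context has $\kappa\ge\sqrt k/n^\delta$, and no context above it accesses the strings. It suffices to answer the queries of the cut contexts with ratio $1+\eps'$, for a small constant $\eps'$, using fresh randomness.

For every cut context, we read $X_{I'}$ completely. Since $|I'|\le\sqrt k\cdot|I'|/\kappa$, this takes at most $n^{1+\delta}/\sqrt k$ queries in expectation.

For every dyadic interval $Z$ of $Y$, we apply Lemma~\ref{lem:asym} with the strings exchanged, with accuracy $\eps'/2$ and threshold $m_0=\lceil\sqrt k/n^{2\delta}\rceil$. This takes $\Ot(n^{1+3\delta}/\sqrt k)$ queries to $Y$ in expectation. For every substring $X'$ of a string $X_{I'}$ that we have read, we now obtain w.h.p.\ an estimate between $\ED(X',Y_Z)$ and $(1+\eps'/2)\ED(X',Y_Z)+2m_0$.

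A query to a cut context compares $X_{I'}$ with an interval of $Y$, unless its value is given directly by Fact~\ref{fct:basic}(a). That interval consists of $\Oh(\log n)$ dyadic intervals and known padding. The distance is the minimum, over all partitions of $X_{I'}$, of the sum of the distances between corresponding parts. Minimizing the sum of the estimates instead loses a factor $1+\eps'/2$ and an additive term $\Oh(m_0\log n)\le\eps'\kappa/2$. So the answer has ratio $1+\eps'$.

All positions are chosen before any character is read. Rescaling $\delta$ completes the proof.
\end{proof}

\end{document}
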